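\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\usepackage[left=2.6cm,right=2.6cm,top=2.9cm,bottom=2.9cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[Rigidity for fractional higher order $Q$-curvature]{Rigidity of metrics with constant fractional higher order $Q$-curvature on Einstein manifolds and their cylinders}
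\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the method of moving spheres to manifolds with a lower Ricci bound, for conformally invariant equations of arbitrary real order. This yields Obata's theorem for the $Q$-curvature of every real order $0<2\sigma<n+2$: on a closed positive Einstein manifold other than the sphere, a conformal metric with constant $Q_{2\sigma}$-curvature is a multiple of the Einstein metric. For $0<2\sigma<n$, it also yields the Caffarelli--Gidas--Spruck symmetry theorem on the product of such a manifold with a line or a hyperbolic space, without any growth assumption. In particular, the complete conformal metrics with constant positive $Q_{2\sigma}$-curvature on the cylinder over such a manifold are exactly the cylindrical and Delaunay metrics. The main difficulty is that there are no reflections, and no maximum principle when $\sigma>1$. We replace both by an explicit extension of the potential of each superlevel set to the interior of a light cone, which obeys a sharp gradient estimate.
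\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

A basic question in conformal geometry is to find all metrics of constant curvature in a given conformal class. We consider it for the curvatures $Q_{2\sigma}$ attached to the conformally covariant operators $P_{2\sigma}$ of Graham, Jenne, Mason, and Sparling \cite{GJMS} and to their fractional counterparts \cite{GZ,ChangGonzalez}. The answer is known for all orders $2\sigma<n$ on the round sphere and on the twice punctured round sphere, where one finds the bubbles and the Delaunay metrics. These are the building blocks in the gluing construction of Andrade, Wei, and Ye \cite{AWY}, who single out the classification of limit solutions as the main challenge and suggest passing to non-round backgrounds. The classification arguments that cover all orders start from the method of moving planes or spheres, and so they use the reflections of the round sphere. We show that a lower bound on the Ricci curvature can take the place of these reflections.

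Throughout the paper, $(M^d,g)$ is a closed connected Riemannian manifold of dimension $d\geqslant2$. Our hypothesis is
\begin{equation}\tag{$\mathscr H$}\label{H}
\Ric_g\geqslant (d-1)g,\quad\text{and $(M,g)$ is not isometric to the unit sphere $\mathbb S^d$.}
\end{equation}
Up to scaling, it includes every non-spherical Einstein manifold with positive scalar curvature.

Let us begin with the closed case, in which we write $n=d$. For $\sigma>0$, set
\begin{equation}\label{defP}
P_{2\sigma}=\frac{\Gamma\left(B+\frac12+\sigma\right)}{\Gamma\left(B+\frac12-\sigma\right)},\quad B=\sqrt{-\Delta_g+\frac{(d-1)^2}{4}},\quad \gamma=\frac{n-2\sigma}{2},\quad \gamma'=\frac{n+2\sigma}{2}.
\end{equation}
Suppose that $\Ric_g=(n-1)g$. For integer $\sigma$, this is the GJMS operator of $g$ \cite{Gover,FG}. For other $\sigma$, it is the fractional GJMS operator of the canonical Einstein filling $\mathrm dt^2+\sinh^2(t)g$, by the same separation of variables as on hyperbolic space. Fractional curvatures always refer to this filling. A metric $\bar g=w^{-2}g$ has constant $Q_{2\sigma}$-curvature precisely when, for some $\Lambda\in\R$,
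\begin{equation}\tag{$\mathcal Q_{2\sigma}$}\label{Q}
\begin{cases}
P_{2\sigma}(w^{-\gamma})=\Lambda w^{-\gamma'}, & \text{if } 2\sigma\neq n,\\
-P_{n}(\ln w)+\Gamma(n)=\Lambda w^{-n}, & \text{if } 2\sigma=n.
\end{cases}
\end{equation}
Our first result is Obata's theorem for all real orders below $n+2$.

\begin{theorem}\label{thm:obata}
Let $(M^n,g)$ satisfy \eqref{H} and let $\sigma\in(0,\frac n2+1)$. Then every smooth positive solution to \eqref{Q} is constant. In particular, on a closed Einstein manifold with positive scalar curvature which is not a round sphere, every conformal metric with constant $Q_{2\sigma}$-curvature is a constant multiple of the Einstein metric.
\end{theorem}

We now turn to singular metrics. The complement of $\mathbb S^{k-1}$ in $\mathbb S^n$ is conformal to $\mathbb H^k\times\mathbb S^{n-k}$. Its non-round analogue is
\[
Z_k=\mathbb H^k\times M,\qquad n=k+d,
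\]
where $\mathbb H^1=\R$ and $\mathbb H^0$ is a point. When $g$ is Einstein, these are special Einstein products; see \cite{CaseMalchiodi}. For $\sigma\in(0,\frac n2)$, let $\cR_\sigma$ be the Green kernel of order $2\sigma$ on $Z_k$. For $k=0$, it is the kernel of $P_{2\sigma}^{-1}$. For $k\geqslant1$, the manifold $Z_k$ is conformal to $\R^{k-1}\times\cC$, where $\cC$ is the metric cone over $M$, and $\cR_\sigma$ is the conformal transform of the kernel of $(-\Delta)^{-\sigma}$. An explicit formula is given in \eqref{defR}. As in \cite{AWY}, we work with the dual equation
\begin{equation}\tag{$\mathcal Q'_{2\sigma,k}$}\label{Qdual}
u=\int_{Z_k}\cR_\sigma(\,\cdot\,,\mathrm y)f(u(\mathrm y))\ud \mathrm y\quad\text{on}\quad Z_k.
\end{equation}
Let $p=\gamma'/\gamma=\frac{n+2\sigma}{n-2\sigma}$. We assume that $f:(0,+\infty)\to(0,+\infty)$ is continuous and that
\begin{equation}\label{hypf}
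f(s)\ \text{is nondecreasing}\quad\text{and}\quad s^{-p}f(s)\ \text{is nonincreasing}.
\end{equation}
This allows all subcritical powers. The choice $f(s)=s^p$ describes conformal metrics with constant positive $Q_{2\sigma}$-curvature. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M^d,g)$ satisfy \eqref{H}, let $k\geqslant0$, $n=k+d$, and $\sigma\in(0,\frac n2)$. Assume that $f$ satisfies \eqref{hypf}. Then every positive solution $u\in C^1(Z_k)$ to \eqref{Qdual} is independent of the variable in $M$.
\end{theorem}

No completeness, boundedness, or finite energy condition is imposed. The sphere has to be excluded in both theorems because of the bubbles.

To our knowledge, the earlier results closest to Theorem~\ref{thm:obata} are the following.

\begin{theoremletter}
Let $(M^n,g)$ be a closed Einstein manifold with positive scalar curvature which is not a round sphere. A conformal metric with constant $Q_{2\sigma}$-curvature is a constant multiple of $g$ if $\sigma=1$ \textup{(Obata \cite{Obata71})}, if $\sigma=2$ and $n\geqslant3$ \textup{(V\'etois \cite{Vetois})}, or if $\sigma=3$ and $n\geqslant6$ \textup{(Lin and Wu \cite{LinWu})}.
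\end{theoremletter}

For $\sigma=1$, subcritical equations under a lower Ricci bound are treated in \cite{GidasSpruck,BVV}. Case \cite{Case} simplified and extended V\'etois' argument. Escobar \cite{Escobar} proved an analogue for the boundary Yamabe problem, which is related to $\sigma=\frac12$. All these proofs rest on integral identities found separately for each order. The extension to general orders is recorded as an open problem by Case and Gover \cite[Section~4.2]{CaseGover}; see also \cite{LinWu}.

On the twice punctured sphere, the classification began with Caffarelli, Gidas, and Spruck \cite{CGS} and continued, among other works, in \cite{FrankKonig,Konig}. It was recently completed by Andrade, DelaTorre, K\"onig, Ratzkin, Wei, and Yang \cite[Theorem~1]{ADKRWY}, where the case $\sigma<1$ is credited to Jin, Liao, and Xiong. Combined with the case of a removable singularity \cite{CLO,Li}, it reads as follows.

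\begin{theoremletter}\label{thm:flat}
Let $\sigma\in(0,\frac n2)$ and let $\tilde u$ be a positive continuous solution to the integral equation $\tilde u=(-\Delta)^{-\sigma}\tilde u^p$ in $\R^n\setminus\{0\}$. Then either $\tilde u(y)=c_1(c_2+|y-y_0|^2)^{-\gamma}$, or $\tilde u(y)=|y|^{-\gamma}v(-\ln|y|)$, where $v$ is a constant or a periodic Delaunay profile. The Delaunay profiles form a one-parameter family up to translation, parametrized by their minimum.
\end{theoremletter}

Theorem~\ref{thm:main} carries this classification over to every cylinder $\R\times M$.

\begin{corollary}\label{cor:delaunay}
Let $(M^{n-1},g)$ satisfy \eqref{H}, let $k=1$, $\sigma\in(0,\frac n2)$, and $f(s)=s^p$. Then every positive $C^1$ solution to \eqref{Qdual} has the form $u(t,x)=v(t)$, where $v$ is the constant or a Delaunay profile from Theorem~\ref{thm:flat}, or a multiple of $\cosh(t-T)^{-\gamma}$. The metric $u^{2/\gamma}(\mathrm dt^2+g)$ is complete exactly in the first two cases. If $\sigma$ is an integer, the same holds for every smooth positive $u$ such that $\tilde u=r^{-\gamma}u(-\ln r,x)$ solves $(-\Delta)^\sigma\tilde u=\tilde u^p$ on $\cC$.
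\end{corollary}

Thus the moduli space of complete metrics on the cylinder over a positive Einstein manifold is the same as on the twice punctured sphere. Another consequence is that positive Einstein metrics minimize the volume-normalized total $Q_{2\sigma}$-curvature in their conformal class. This is the analogue of the sharp inequality on the sphere \cite{Beckner}; see \cite{Ilias} for $\sigma=1$ and \cite{Case} for $\sigma=2$.

\begin{corollary}\label{cor:sobolev}
Let $(M^n,g)$ satisfy \eqref{H} and let $\sigma\in(0,\frac n2)$. Then
\[
\frac{\Gamma(\gamma')}{\Gamma(\gamma)}\vol(M)^{\frac{2\sigma}{n}}\|u\|^2_{L^{p+1}(M)}\leqslant\int_MuP_{2\sigma}u\ud x\quad\text{for all}\quad u\in H^\sigma(M).
\]
\end{corollary}

Let us describe the proof. We extend $u$ to a homogeneous function on the light cone of the Lorentzian product $\R^{1,k}\times\cC$, as in the ambient construction \cite{FG}. In the round case, two points of the light cone are exchanged by a Lorentz reflection, and the size of the corresponding sphere is measured by the slope of the chord joining them. The slope makes sense on any cone. We therefore compare the solution at all pairs of points with slope larger than $\lambda$, and we lower $\lambda$ from $1$ to $0$.

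The essential step is to show that the Green operator preserves this comparison. We split the nonlinearity into superlevel sets and extend the potential of each of them to the interior of the light cone, using an explicit Bessel weight. The required inequality then becomes a gradient estimate, which follows from the Bochner formula and is strict unless $M$ is the sphere. This step does not involve $\sigma$, which explains why all orders can be treated together.

The continuity argument is modeled on the classical method of moving spheres \cite{CGS,LiZhu,CLO,Li}. Two-point comparisons are a familiar substitute for symmetry under Ricci bounds in second order problems; see \cite{AC}. Our gradient estimate is in the spirit of Cheng and Yau \cite{ChengYau} and of the domination of semigroups \cite{HSU}, and the Bessel kernel comes from Cheeger's analysis on cones \cite{Cheeger}. The main new ingredient is the extension in Proposition~\ref{prop:reflection}. The argument does not reach orders $2\sigma\geqslant n+2$, nor fractional operators defined by other fillings.

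The paper is organized as follows. Section~\ref{sec:notations} fixes the notation. Section~\ref{sec:dual} expresses the Green kernel through a Bessel kernel on the cone. Section~\ref{sec:gradient} contains the gradient estimate, and Section~\ref{sec:reflection} the substitute for the reflection inequality. In Section~\ref{sec:moving}, we move the spheres and prove the results above. Appendix~\ref{app:bessel} lists the facts on Bessel functions that we need, and Appendix~\ref{app:integer} derives the dual equation from the differential one at integer orders.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Notations}\label{sec:notations}
The following conventions are used in the rest of the text. We always assume $\Ric_g\geqslant(d-1)g$.
\begin{itemize}
\item $\nu=\frac{d-1}{2}$, and $\{\varphi_j\}_{j\geqslant0}$ is an orthonormal basis of real eigenfunctions, $B\varphi_j=\mu_j\varphi_j$. Here $\mu_0=\nu$, and $\mu_j\geqslant\nu+1$ for $j\geqslant1$ by the Lichnerowicz estimate.
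\item A \emph{finite sum} is a finite linear combination of the $\varphi_j$. Finite sums are dense in $C^0(M)$ and in $H^1(M)$.
\item $\kappa_j(z)=z^{-\nu}I_{\mu_j}(z)$, where $I_\mu$ is the modified Bessel function.
\item $\cC=(0,+\infty)\times M$ carries the metric $g_\cC=\mathrm dr^2+r^2g$. Its points are $X=(r,x)$ and $Y=(\rho,y)$, with $\mathrm dY=\rho^d\ud\rho\ud y$, and $\tau X=(\tau r,x)$ for $\tau>0$. Its completion is $\overline\cC=\cC\cup\{o\}$.
\item $\nabla$, $\Delta$, $\Ric$, and $\dist$ refer to $\cC$ unless stated otherwise. Tangent spaces along a ray are identified by parallel transport, so that $T_X\cC=\R\partial_r\oplus(T_xM,g)$.
\item $\bX=r\partial_r$ and $\bY=\rho\partial_\rho$. One has $\nabla\bX=\mathrm{Id}$, $\Ric\geqslant0$, and $\Ric(\bX)=0$.
\item $\mathbb H^k=\{\xi=(\xi_0,\bar\xi)\in\R\times\R^k:\xi_0=(1+|\bar\xi|^2)^{1/2}\}$. Its volume element is $\mathrm d\bar\xi/\xi_0$, and its distance $\delta$ is given by $\cosh\delta(\xi,\eta)=\xi_0\eta_0-\bar\xi\cdot\bar\eta$. For $k=0$, integrals over $\R^k$ and $\mathbb H^k$ are omitted.
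\item $\theta_m(X)=(|m|^2+r^2)^{1/2}$ for $m\in\R^k$. One has
\begin{equation}\label{theta}
\nabla\theta_m=\bX/\theta_m,\qquad|\nabla\theta_m|\leqslant1,\qquad\nabla^2\theta_m=(g_\cC-\mathrm d\theta_m\otimes\mathrm d\theta_m)/\theta_m\geqslant0.
\end{equation}
\end{itemize}

\section{Dual representation formula}\label{sec:dual}
In this section, $M$ is allowed to be the unit sphere.

\subsection{The Bessel kernel}
For $z>0$ and $\alpha\in L^2(M)$, we define
\[
K_z(x,y)=\sum_{j\geqslant0}\kappa_j(z)\varphi_j(x)\varphi_j(y),\qquad G_\alpha(r,x)=\int_MK_r(x,y)\alpha(y)\ud y,\qquad \cE(X,Y)=K_{r\rho}(x,y).
\]
When $M=\mathbb S^d$, the kernel $\cE(X,Y)$ is a constant multiple of $e^{X\cdot Y}$.

By Weyl's law, $\mu_j$ grows like a power of $j$, and each $C^l$ norm of $\varphi_j$ grows at most like a power of $\mu_j$. Hence the power series \eqref{series} shows that the sum defining $K_z$ converges with all derivatives, locally uniformly in $z>0$. Let $K_0=\kappa_0(0)/\vol(M)>0$. Since $\kappa_0$ is smooth and even and $\mu_j-\nu\geqslant1$ for $j\geqslant1$, the same series gives
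\begin{equation}\label{smallz}
\|(z\partial_z)^l(K_z-K_0)\|_{C^1(M\times M)}\leqslant C_Rz\quad\text{for}\quad0<z\leqslant R,\quad l=0,1,2.
\end{equation}
Thus $\cE$ is continuous on $\overline\cC\times\overline\cC$, and $|\nabla_X\cE|+|\rho\partial_\rho\nabla_X\cE|\leqslant C\rho$ on bounded sets. Moreover, $G_\alpha$ is smooth on $\cC$, and its derivatives depend continuously on $\alpha\in L^2(M)$. By \eqref{ode},
\begin{equation}\label{helmholtz}
\Delta G_\alpha=G_\alpha\quad\text{on}\quad\cC,\qquad\text{and}\qquad\int_MK_z(x,y)\ud y=\kappa_0(z).
\end{equation}

\begin{lemma}\label{lm:comparison}
Let $\Phi$ be a continuous function on $\cC$ which is bounded above near $o$ and nonpositive for large $r$. Assume that $\Phi$ is smooth and satisfies $\Delta\Phi\geqslant\Phi$ on $\{\Phi>0\}$. Then $\Phi\leqslant0$.
\end{lemma}

\begin{proof}
The function $r^{1-d}$ is harmonic and tends to $+\infty$ at $o$. If $\Phi$ were positive somewhere, then $\Phi-\varepsilon r^{1-d}$ would attain a positive maximum in $\cC$ for small $\varepsilon>0$. At that point, $0\geqslant\Delta\Phi\geqslant\Phi>0$, which is absurd.
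\end{proof}

\begin{lemma}\label{lm:positive}
One has $K_z(x,y)>0$ for all $z>0$ and $x,y\in M$.
\end{lemma}

\begin{proof}
Let $\alpha>0$ be a finite sum. By \eqref{asymp}, $G_\alpha(r,\cdot)/\kappa_0(r)\to\alpha$ uniformly as $r\to+\infty$. Lemma~\ref{lm:comparison} applied to $-G_\alpha$ gives $G_\alpha\geqslant0$, and so $K_z\geqslant0$ by density. For fixed $y$, the function $(r,x)\mapsto K_r(x,y)$ solves $\Delta G=G$, and its integral over $x$ is $\kappa_0(r)>0$. The strong maximum principle finishes the proof.
\end{proof}

\subsection{The Green kernel}
For $\sigma>0$, let $c_{k,\sigma}=(2\pi)^{\frac{1-k}{2}}2^{-\sigma}\Gamma(\sigma)^{-1}$. For $\sigma\in(0,\frac n2)$, we set
\begin{equation}\label{defR}
\cR_\sigma((\xi,x),(\eta,y))=c_{k,\sigma}\int_0^{\infty}z^{\gamma-1}e^{-z\cosh\delta(\xi,\eta)}K_z(x,y)\ud z\in(0,+\infty].
\end{equation}
Let us check that this is the kernel described in the introduction. For $k\geqslant1$, half-space coordinates $(\zeta,r)\in\R^{k-1}\times(0,+\infty)$ on $\mathbb H^k$ identify the metric of $Z_k$ with $r^{-2}(|\mathrm d\zeta|^2+g_\cC)$.

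\begin{proposition}\label{prop:green}
Let $\sigma\in(0,\frac n2)$.
\begin{itemize}
\item[{\rm (i)}] If $k=0$, then $\int_M\cR_\sigma(\cdot,y)\phi(y)\ud y=P_{2\sigma}^{-1}\phi$ for all $\phi\in C^\infty(M)$.
\item[{\rm (ii)}] If $k\geqslant1$, then $(r\rho)^{-\gamma}\cR_\sigma$ is the kernel of $(-\Delta)^{-\sigma}=\Gamma(\sigma)^{-1}\int_0^\infty\tau^{\sigma-1}e^{\tau\Delta}\ud\tau$ on $\R^{k-1}\times\cC$. In particular, for $f(s)=s^p$, Eq.~\eqref{Qdual} says that $\tilde u=r^{-\gamma}u$ solves $\tilde u=(-\Delta)^{-\sigma}\tilde u^p$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i), expand $\phi$ in eigenfunctions and apply \eqref{mellin} to each term, noting that $\gamma-1-\nu=-\sigma-\frac12$. Termwise integration is allowed because the coefficients of $\phi$ decay rapidly.

For (ii), the heat kernel of $\cC$ is $(2\tau)^{-\frac{d+1}{2}}e^{-(r^2+\rho^2)/(4\tau)}K_{z}(x,y)$ with $z=r\rho/(2\tau)$; see \cite{Cheeger}. Since $2r\rho\cosh\delta=|\zeta-\zeta'|^2+r^2+\rho^2$, the heat kernel of $\R^{k-1}\times\cC$ equals
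\begin{equation}\label{heat}
(2\pi)^{\frac{1-k}{2}}(2\tau)^{-\frac n2}e^{-z\cosh\delta}K_z(x,y).
\end{equation}
Changing variables from $\tau$ to $z$ gives the first assertion. The second follows from $\gamma p=\gamma'$ and $\gamma+\gamma'=n$.
\end{proof}

\section{Gradient estimates for the Bessel kernel}\label{sec:gradient}
This section contains the only use of the Bochner formula. When $M=\mathbb S^d$, the field $W$ below is a multiple of $\int e^{X\cdot y}(\alpha(y)y+\nabla_g\beta(y))\ud y$, and the non-strict estimate is the triangle inequality.

\begin{lemma}\label{lm:link}
Assume \eqref{H}. Let $\alpha\in L^2(M)$, $\beta\in H^1(M)$, and $\omega=(\alpha^2+|\nabla_g\beta|^2)^{1/2}$. Then the vector field
\[
W=\nabla\big(G_\alpha+(d-1)G_\beta+r\partial_rG_\beta\big)-G_\beta\bX
\]
satisfies $|W|\leqslant G_\omega$ on $\cC$. The inequality is strict at every point, unless $\omega=0$ almost everywhere.
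\end{lemma}

\begin{proof}
We divide the proof into three claims.

\smallskip
\noindent{\bf Claim 1:} Where $W\neq0$, the unit field $\mathbf e=W/|W|$ satisfies
\begin{equation}\label{kato}
\Delta|W|=|W|\big(1+|\nabla\mathbf e|^2+\Ric(\mathbf e,\mathbf e)\big).
\end{equation}

Let $H=G_\alpha+(d-1)G_\beta+r\partial_rG_\beta$. From \eqref{helmholtz} and $\Delta(r\partial_r)=(r\partial_r+2)\Delta$, we get $\Delta H=H+2G_\beta$. For the connection Laplacian on vector fields, the Bochner formula and $\nabla\bX=\mathrm{Id}$ give
\[
\Delta\nabla H=\nabla H+2\nabla G_\beta+\Ric(\nabla H)\quad\text{and}\quad\Delta(G_\beta\bX)=G_\beta\bX+2\nabla G_\beta.
\]
Since $\Ric(\bX)=0$, it follows that $\Delta W=W+\Ric(W)$. Now \eqref{kato} follows from the identity $\langle\Delta W,\mathbf e\rangle=\Delta|W|-|W||\nabla\mathbf e|^2$.

\smallskip
\noindent{\bf Claim 2:} One has $|W|\leqslant G_\omega$.

By density, we may assume that $\alpha$ and $\beta$ are finite sums. Using \eqref{ode}, we find
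\begin{align*}
W&=\kappa_j'(r)\varphi_j\,\partial_r+\frac{\kappa_j(r)}{r}\nabla_g\varphi_j &&\text{if }(\alpha,\beta)=(\varphi_j,0),\\
W&=(\mu_j^2-\nu^2)\frac{\kappa_j(r)}{r}\varphi_j\,\partial_r+\Big(\kappa_j'(r)+(d-1)\frac{\kappa_j(r)}{r}\Big)\nabla_g\varphi_j &&\text{if }(\alpha,\beta)=(0,\varphi_j).
\end{align*}
Hence $W$ is bounded near $o$. Moreover, \eqref{asymp} shows that $W/\kappa_0(r)\to\alpha\partial_r+\nabla_g\beta$ uniformly as $r\to+\infty$. Let $\omega'>\omega$ be a finite sum. Then $\Phi=|W|-G_{\omega'}$ is negative for large $r$. On $\{\Phi>0\}$, we have $W\neq0$ by Lemma~\ref{lm:positive}, and so $\Delta\Phi\geqslant\Phi$ by \eqref{kato}. Lemma~\ref{lm:comparison} gives $|W|\leqslant G_{\omega'}$, and we let $\omega'\to\omega$ uniformly.

\smallskip
\noindent{\bf Claim 3:} If $\omega\not\equiv0$, then $|W|<G_\omega$ everywhere.

In this case $G_\omega>0$. Suppose that $\Phi=|W|-G_\omega\leqslant0$ vanishes somewhere. Near any of its zeros, $W\neq0$ and $\Delta\Phi\geqslant\Phi$. By the strong maximum principle, the zero set is open, and thus $\Phi\equiv0$. Then $\Delta|W|=|W|$, and \eqref{kato} shows that $\mathbf e$ is a parallel unit field on $\cC$. The function $b=\langle\mathbf e,\bX\rangle$ satisfies $\nabla b=\mathbf e$. Therefore $r\partial_rb=b$, that is, $b=rb_0(x)$ with $b_0\not\equiv0$. The equation $\nabla^2b=0$ becomes $\nabla_g^2b_0=-b_0g$. By Obata's characterization \cite{Obata62}, a closed connected manifold of dimension at least two which carries such a function is the unit sphere. This contradicts \eqref{H}.
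\end{proof}

Next, we integrate this estimate in the radial variable.

\begin{lemma}\label{lm:cone}
Assume \eqref{H}. Let $\phi$ be Lipschitz on $\cC$, and let $\psi$ be measurable with $\rho\psi$ bounded. Assume that both vanish outside a bounded set, and put $V=\nabla\phi+\psi\bY$. Then, for all $X\in\cC$,
\begin{equation}\label{domination}
\left|\int_\cC\big(\psi(Y)\nabla_X\cE(X,Y)-\phi(Y)\cE(X,Y)\bX\big)\ud Y\right|\leqslant\int_\cC\cE(X,Y)|V(Y)|\ud Y.
\end{equation}
The inequality is strict, unless $V=0$ almost everywhere.
\end{lemma}

\begin{proof}
For almost every $\rho>0$, let $W_\rho$ be the field of Lemma~\ref{lm:link} associated with
\[
\alpha=(\partial_\rho\phi+\rho\psi)(\rho,\cdot)\quad\text{and}\quad\beta=\rho^{-1}\phi(\rho,\cdot).
\]
For this choice $\omega=|V(\rho,\cdot)|$. Evaluating the estimate at the point $\rho X$, we obtain
\begin{equation}\label{slice}
|W_\rho(\rho X)|\leqslant\int_M\cE(X,(\rho,y))|V(\rho,y)|\ud y,
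\end{equation}
with strict inequality whenever $V(\rho,\cdot)\not\equiv0$. Any function $H$ satisfies $(\nabla H)(\rho X)=\rho^{-1}\nabla_X[H(\rho X)]$, and the field $r\partial_r$ takes the value $\rho\bX$ at $\rho X$. Consequently,
\begin{align*}
\rho^dW_\rho(\rho X)&=\rho^{d-1}\nabla_X\int_M\Big((\partial_\rho\phi+\rho\psi)\cE+\frac{d-1}{\rho}\phi\cE+\phi\,\partial_\rho\cE\Big)\ud y-\rho^d\bX\int_M\phi\cE\ud y\\
&=\int_M\big(\psi\nabla_X\cE-\phi\cE\bX\big)\rho^d\ud y+\int_M\partial_\rho\big(\rho^{d-1}\phi\nabla_X\cE\big)\ud y.
\end{align*}
By \eqref{smallz}, the last term integrates to zero over $\rho\in(0,+\infty)$. The lemma follows by multiplying \eqref{slice} by $\rho^d$ and integrating.
\end{proof}

\section{Reflection inequality}\label{sec:reflection}

\subsection{Monotone functions}
The following notion replaces the comparison of a function with its Kelvin transforms.

\begin{definition}
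Let $m\in\R^k$ and $\lambda\in[0,1]$. We say that $\Phi:\cC\to\R$ is $(m,\lambda)$-decreasing if
\[
\Phi(X)\geqslant\Phi(X')\quad\text{whenever}\quad\theta_m(X')-\theta_m(X)>\lambda\dist(X,X').
\]
\end{definition}

The points $(\theta_m(X),m,X)$ form the future light cone of $\R^{1,k}\times\cC$. The condition on $X$ and $X'$ says that the chord joining the corresponding two points has slope larger than $\lambda$.

\subsection{An explicit weight}
Let $J(\varsigma)=\sum_{l\geqslant0}4^{-l}(l!)^{-2}\varsigma^l$, so that $J(\varsigma)=I_0(\sqrt\varsigma)$ for $\varsigma\geqslant0$. This function is entire, is positive on $[0,+\infty)$, and satisfies $\varsigma J''+J'=J/4$. For $a,b,s,t\in\R$, we define
\[
\Omega(a,b,s,t)=e^{-ab}J\big((a^2-s^2)(b^2-t^2)\big)\quad\text{and}\quad\Pi(a,b,s,t)=\int_t^b\Omega(a,b',s,t)\ud b'.
\]
For $t>0$, we also set $\Xi=-t^{-1}\partial_t\Pi$.

\begin{lemma}\label{lm:weight}
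One has
\[
\Xi|_{a=s}=t^{-1}e^{-st},\qquad\partial_a\Xi=-\Omega,\qquad\partial_s\Xi=-s\Pi.
\]
\end{lemma}

\begin{proof}
Write $S=a^2-s^2$, $T=b^2-t^2$, and $\Upsilon=2e^{-ab}SJ'(ST)$. Then $\partial_t\Omega=-t\Upsilon$ and $\Omega|_{b=t}=e^{-at}$, whence
\[
\Xi=t^{-1}e^{-at}+\int_t^b\Upsilon(a,b',s,t)\ud b'.
\]
The first identity follows because $\Upsilon=0$ when $a=s$. The equation for $J$ says that $\partial_S(SJ'(ST))=J(ST)/4$. Therefore
\[
\partial_s\Upsilon=-s\Omega\quad\text{and}\quad\partial_a\Upsilon=a\Omega-b\Upsilon=-\partial_b\Omega.
\]
Integrating in $b'$, we get $\partial_s\Xi=-s\Pi$ and $\partial_a\Xi=-e^{-at}-(\Omega-e^{-at})=-\Omega$.
\end{proof}

\subsection{Potentials of monotone sets}
For $m,m'\in\R^k$ and a bounded open set $A\subset\cC$, let
\begin{equation}\label{defU}
\cU_{m,m',A}(X)=\int_Ae^{-\theta_m(X)\theta_{m'}(Y)}\cE(X,Y)\frac{\mathrm dY}{\theta_{m'}(Y)}\quad\text{for}\quad X\in\overline\cC.
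\end{equation}
The next statement is the core of the paper.

\begin{proposition}\label{prop:reflection}
Assume \eqref{H}. Let $m,m'\in\R^k$ and $\lambda\in(0,1]$. Let $A\subset\cC$ be a nonempty bounded open set whose indicator function is $(m',\lambda)$-decreasing. Then $\cU=\cU_{m,m',A}$ has the following properties.
\begin{itemize}
\item[{\rm (i)}] If $X,X'\in\overline\cC$ are distinct and $\theta_m(X')-\theta_m(X)\geqslant\lambda\dist(X,X')$, then $\cU(X)>\cU(X')$.
\item[{\rm (ii)}] If $X\in\cC$ and $v\in T_X\cC$ is a unit vector with $\partial_v\theta_m(X)\geqslant\lambda$, then $\partial_v\cU(X)<0$.
\end{itemize}
\end{proposition}

\begin{proof}
The proof has three steps.

\smallskip
\noindent{\bf Step 1:} There is a $\lambda$-Lipschitz function $h$ on $\cC$ such that $h\geqslant\theta_{m'}$ on $A$ and $h\leqslant\theta_{m'}$ on $\cC\setminus A$.

We take
\[
h(Y)=\inf_{Y'\in\cC\setminus A}\big(\theta_{m'}(Y')+\lambda\dist(Y',Y)\big).
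\]
Only the inequality on $A$ needs a comment. If $Y\in A$ and $Y'\notin A$, then $\mathbf 1_A(Y')<\mathbf 1_A(Y)$. The hypothesis on $A$ then forces $\theta_{m'}(Y)-\theta_{m'}(Y')\leqslant\lambda\dist(Y',Y)$, as required.

\smallskip
\noindent{\bf Step 2:} There is a function $\cW\in C^0(\R\times\overline\cC)\cap C^1(\R\times\cC)$ such that $\cW(\theta_m(X),X)=\cU(X)$ and
\begin{equation}\label{keygradient}
|\nabla_X\cW(a,X)|<-\lambda\,\partial_a\cW(a,X)\quad\text{for all}\quad X\in\cC\quad\text{and}\quad a\geqslant\theta_m(X).
\end{equation}

In this step, $\Omega$, $\Pi$, and $\Xi$ are evaluated at $(a,h(Y),\theta_m(X),\theta_{m'}(Y))$. We set
\[
\cW(a,X)=\int_A\cE(X,Y)\,\Xi\ud Y.
\]
Since $\theta_{m'}(Y)\geqslant\rho$, we have $|\Xi|\leqslant C/\rho$ on $A$, locally uniformly in $(a,X)$. Together with \eqref{smallz} and Lemma~\ref{lm:weight}, this gives the stated regularity and the identity $\cW(\theta_m(X),X)=\cU(X)$. From Lemma~\ref{lm:weight} and \eqref{theta}, we also get
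\begin{equation}\label{derivW}
\partial_a\cW=-\int_A\cE\,\Omega\ud Y\quad\text{and}\quad\nabla_X\cW=\int_A\big(\Xi\,\nabla_X\cE-\Pi\,\cE\,\bX\big)\ud Y.
\end{equation}

Fix $X\in\cC$ and $a\geqslant\theta_m(X)$. By Step 1, the argument of $J$ in $\Omega$ is nonnegative on $A$. Hence $\Omega>0$ on $A$, and $\partial_a\cW<0$. We apply Lemma~\ref{lm:cone} with $\phi=\mathbf 1_A\Pi$ and $\psi=\mathbf 1_A\Xi$. Since $\Pi(a,t,s,t)=0$, Step 1 shows that
\[
\phi=\Pi\big(a,\max\{h,\theta_{m'}\},\theta_m(X),\theta_{m'}\big)\quad\text{on all of}\quad\cC,
\]
so $\phi$ is Lipschitz. Its gradient vanishes almost everywhere on $\cC\setminus A$, because $\phi=0$ there. Almost everywhere on $A$, the chain rule gives $\nabla\phi=\Omega\nabla h-\Xi\bY$. Thus $V=\mathbf 1_A\Omega\nabla h$, and
\[
|\nabla_X\cW|\leqslant\int_A\cE\,\Omega\,|\nabla h|\ud Y\leqslant\lambda\int_A\cE\,\Omega\ud Y=-\lambda\,\partial_a\cW.
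\]
The first inequality is strict if $V\not\equiv0$, and the second is strict if $V\equiv0$. This proves \eqref{keygradient}.

\smallskip
\noindent{\bf Step 3:} Conclusion.

Assertion (ii) follows from \eqref{keygradient}, since $\partial_v\cU=(\partial_v\theta_m)\partial_a\cW+\langle v,\nabla_X\cW\rangle$.

For (i), let $L=\dist(X,X')$ and let $c:[0,L]\to\overline\cC$ be a unit speed shortest path from $X$ to $X'$. By the theorems of Myers and Cheng \cite{Cheng}, \eqref{H} implies $\operatorname{diam}M<\pi$. Hence $c$ avoids $o$ on $(0,L)$, and it is a smooth geodesic there. Let $a(\tau)$ be the affine function with $a(0)=\theta_m(X)$ and $a(L)=\theta_m(X')$. Then $a'\geqslant\lambda$, and the convexity in \eqref{theta} gives $a(\tau)\geqslant\theta_m(c(\tau))$. By \eqref{keygradient},
\[
\frac{\mathrm d}{\mathrm d\tau}\cW(a(\tau),c(\tau))\leqslant\lambda\,\partial_a\cW+|\nabla_X\cW|<0\quad\text{for}\quad0<\tau<L.
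\]
The values of this function at the endpoints are $\cU(X)$ and $\cU(X')$, which proves (i).
\end{proof}

\section{Moving spheres technique}\label{sec:moving}

\subsection{Lifting to the light cone}
Let $u$ be as in Theorem~\ref{thm:main}. For $(m,X)\in\R^k\times\cC$, put $\xi=r^{-1}(\theta_m(X),m)\in\mathbb H^k$ and
\[
U(m,X)=r^{-\gamma}u(\xi,x),\qquad F(m,X)=r^{-\gamma'}f(u(\xi,x))=r^{-\gamma'}f(r^\gamma U(m,X)).
\]
The function $U$ is of class $C^1$ and homogeneous under $(m,X)\mapsto(\tau m,\tau X)$. For $m'\in\R^k$ and $\ell>0$, let
\[
A(m',\ell)=\{Y\in\cC:F(m',Y)>\ell\}.
\]
This set is open. It is also bounded, because $\rho^{-1}(\theta_{m'}(Y),m')\to(1,0)$ as $\rho\to+\infty$, so that $F(m',Y)=\mathcal O(\rho^{-\gamma'})$.

\begin{lemma}\label{lm:lift}
For all $(m,X)\in\R^k\times\cC$, one has
\begin{align}
U(m,X)&=c_{k,\sigma}\int_{\R^k}\int_\cC e^{m\cdot m'-\theta_m(X)\theta_{m'}(Y)}\cE(X,Y)F(m',Y)\frac{\mathrm dY\ud m'}{\theta_{m'}(Y)}\label{lift1}\\
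&=c_{k,\sigma}\int_{\R^k}\int_0^\infty e^{m\cdot m'}\,\cU_{m,m',A(m',\ell)}(X)\ud\ell\ud m'.\label{lift2}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{lift1}, substitute $(\theta_{m'}(Y),m')=\rho\eta$ with $\eta\in\mathbb H^k$. The measure becomes $\rho^{n-1}\ud\rho\ud\eta\ud y$, and the exponent becomes $-r\rho\cosh\delta(\xi,\eta)$. Since $n-\gamma'=\gamma$, the substitution $z=r\rho$ turns the right-hand side into $r^{-\gamma}\int_{Z_k}\cR_\sigma f(u)$, which is $U(m,X)$. Formula \eqref{lift2} follows from $F(m',\cdot)=\int_0^\infty\mathbf 1_{A(m',\ell)}\ud\ell$. All integrands are nonnegative, so the order of integration is irrelevant.
\end{proof}

We use \eqref{lift1} to define $U(m,o)\in(0,+\infty]$. Then \eqref{lift2} also holds at $X=o$, and $U$ is lower semicontinuous on $\R^k\times\overline\cC$ by Fatou's lemma.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
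For $\lambda\in[0,1]$, consider the property
\begin{equation}\tag{$\mathscr M_\lambda$}
U(m,\cdot)\ \text{is $(m,\lambda)$-decreasing for every}\ m\in\R^k.
\end{equation}
It holds vacuously for $\lambda=1$, since $\theta_m$ is $1$-Lipschitz. Let $\lambda_0$ be the infimum of those $\lambda$ for which it holds. The definition involves a strict inequality, so $(\mathscr M_{\lambda_0})$ holds. We assume that $\lambda_0>0$ and reach a contradiction in three steps.

\smallskip
\noindent{\bf Step 1:} The function $F(m',\cdot)$ is $(m',\lambda_0)$-decreasing for every $m'\in\R^k$.

Let $\theta_{m'}(Y')-\theta_{m'}(Y)>\lambda_0\dist(Y,Y')$. Then $\rho'>\rho$ and $U(m',Y)\geqslant U(m',Y')$. By \eqref{hypf} and $\gamma'=p\gamma$, the expression $\rho^{-\gamma'}f(\rho^\gamma U)$ is nondecreasing in $U$ and nonincreasing in $\rho$. Hence $F(m',Y)\geqslant F(m',Y')$.

\smallskip
\noindent{\bf Step 2:} For every $m\in\R^k$, the function $U(m,\cdot)$ has properties (i) and (ii) of Proposition~\ref{prop:reflection} with $\lambda=\lambda_0$.

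By Step 1, the proposition applies to every nonempty set $A(m',\ell)$. Since $F>0$, the pairs $(m',\ell)$ with $A(m',\ell)\neq\varnothing$ have positive measure. In (i), necessarily $X'\neq o$, so $U(m,X')$ is finite. Thus (i) follows from \eqref{lift2}.

For (ii), let $X_\tau=\exp_X(\tau v)$ with $\tau>0$ small. By convexity, $\theta_m(X_\tau)-\theta_m(X)\geqslant\lambda_0\tau$. For each potential $\cU$ in \eqref{lift2}, the quotient $\tau^{-1}(\cU(X)-\cU(X_\tau))$ is therefore nonnegative. It has a positive limit as $\tau\to0$ when the corresponding set is nonempty. Fatou's lemma gives $-\partial_vU(m,X)>0$.

\smallskip
\noindent{\bf Step 3:} Property $(\mathscr M_\lambda)$ holds for some $\lambda<\lambda_0$.

Otherwise, there are $0<\lambda_j\nearrow\lambda_0$, $m_j\in\R^k$, and $X_j,X_j'\in\cC$ such that
\begin{equation}\label{badpairs}
\theta_{m_j}(X_j')-\theta_{m_j}(X_j)>\lambda_j\dist(X_j,X_j')\quad\text{and}\quad U(m_j,X_j)<U(m_j,X_j').
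\end{equation}
Both inequalities are invariant under dilations, so we may assume $\theta_{m_j}(X_j')=1$. Then $|m_j|\leqslant1$ and $r_j<r_j'\leqslant1$. Since $\theta_{m_j}$ is a convex function of $r$ with derivative $r_j'$ at $r_j'$, we have
\[
\lambda_j(r_j'-r_j)<\theta_{m_j}(X_j')-\theta_{m_j}(X_j)\leqslant r_j'(r_j'-r_j).
\]
Hence $r_j'>\lambda_j$, and $X_j'$ stays away from the vertex. Along a subsequence, $m_j\to m$, $X_j\to X\in\overline\cC$, and $X_j'\to X'\in\cC$.

Suppose that $X\neq X'$. Then $\theta_m(X')-\theta_m(X)\geqslant\lambda_0\dist(X,X')$. The function $U$ is lower semicontinuous at $(m,X)$ and continuous at $(m,X')$, so $U(m,X)\leqslant U(m,X')$. This contradicts (i).

Suppose now that $X=X'$. The shortest geodesics from $X_j$ to $X_j'$ shrink to $X\in\cC$, and along a subsequence their tangents converge to a unit vector $v\in T_X\cC$. Dividing the two differences in \eqref{badpairs} by $\dist(X_j,X_j')$ and passing to the limit, we obtain $\partial_v\theta_m(X)\geqslant\lambda_0$ and $\partial_vU(m,X)\geqslant0$. This contradicts (ii).

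\smallskip
Step 3 is incompatible with the definition of $\lambda_0$, and thus $\lambda_0=0$. Property $(\mathscr M_0)$ says that $U(m,(r,x))\geqslant U(m,(r',x'))$ for all $r<r'$ and $x,x'\in M$. Letting $r'\to r$ and then exchanging $x$ and $x'$, we see that $U$, and hence $u$, does not depend on $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obata}]
Here $k=0$ and $\theta_0=r$. We drop $m$ and $m'$ from the notation, and we write $\phi=w^{-\gamma'}$ and $\bar\phi$ for its mean value. Integrating \eqref{Q} over $M$, we find that $\Lambda$ has the sign of $\Gamma(\gamma)$ if $\gamma\neq0$, and that $\Lambda\bar\phi=\Gamma(n)$ if $\gamma=0$.

\smallskip
\noindent{\bf Case 1:} $0<\sigma<\frac n2$.

Then $\Lambda>0$. By Proposition~\ref{prop:green}~(i), the function $u=w^{-\gamma}$ solves \eqref{Qdual} with $f(s)=\Lambda s^p$, and Theorem~\ref{thm:main} applies.

\smallskip
\noindent{\bf Case 2:} $\frac n2\leqslant\sigma<\frac n2+1$, that is, $-1<\gamma\leqslant0$.

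We set $F=(rw)^{-\gamma'}$ and
\[
U=\Lambda^{-1}(rw)^{-\gamma}\quad\text{if}\quad\gamma<0,\qquad U=-\Lambda^{-1}\ln(rw)\quad\text{if}\quad\gamma=0.
\]
Notice that $\Lambda<0$ in the first case and $\Lambda>0$ in the second. So $U$ and $F$ are both strictly decreasing functions of $rw$. We claim that, for all $X,X'\in\cC$,
\begin{equation}\label{difference}
U(X)-U(X')=c_{0,\sigma}\int_\cC\big(e^{-r\rho}\cE(X,Y)-e^{-r'\rho}\cE(X',Y)\big)F(Y)\frac{\mathrm dY}{\rho},
\end{equation}
where the integral converges absolutely.

Indeed, $F\ud Y/\rho=\rho^{\gamma-1}\phi(y)\ud\rho\ud y$. The bracket is $\mathcal O(\rho)$ as $\rho\to0$ by \eqref{smallz}. Its $L^1(M)$ norm is $\mathcal O(\rho^{-n/2})$ as $\rho\to+\infty$ by \eqref{helmholtz} and \eqref{asymp}. Since $-1<\gamma<\frac n2$, the integral converges absolutely. For $j\geqslant1$, we have $\mu_j+\frac12\geqslant\frac n2+1>\sigma$. Thus \eqref{mellin} shows that $\phi-\bar\phi$ contributes
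\[
r^{-\gamma}P_{2\sigma}^{-1}(\phi-\bar\phi)(x)-(r')^{-\gamma}P_{2\sigma}^{-1}(\phi-\bar\phi)(x')
\]
to the right-hand side of \eqref{difference}, where the inverse is taken on functions with mean zero. For the constant part, we use
\[
c_{0,\sigma}\int_0^\infty\rho^{\gamma-1}\big(e^{-r\rho}\kappa_0(r\rho)-e^{-r'\rho}\kappa_0(r'\rho)\big)\ud\rho=\frac{\Gamma(\gamma)}{\Gamma(\gamma')}\big(r^{-\gamma}-(r')^{-\gamma}\big).
\]
This identity follows from \eqref{mellin} when $\sigma<\frac n2$. It extends to all $\sigma\in(0,\frac n2+1)$ by analyticity, the right-hand side being $\ln(r'/r)/\Gamma(n)$ when $\gamma=0$. If $\gamma<0$, the two contributions add up to the difference of the values of $r^{-\gamma}P_{2\sigma}^{-1}\phi=U$. If $\gamma=0$, we reach the same conclusion from $-P_n(\ln w)=\Lambda(\phi-\bar\phi)$ and $\bar\phi/\Gamma(n)=1/\Lambda$. This proves \eqref{difference}.

By Fubini's theorem, \eqref{difference} becomes
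\[
U(X)-U(X')=c_{0,\sigma}\int_0^\infty\big(\cU_{A(\ell)}(X)-\cU_{A(\ell)}(X')\big)\ud\ell,\quad\text{where}\quad A(\ell)=\{F>\ell\}.
\]
We can now repeat the preceding proof. Step 1 holds because $F$ is an increasing function of $U$. Step 2 holds for points of $\cC$, with the last formula in place of \eqref{lift2}. In Step 3, the second inequality in \eqref{badpairs} reads $r_jw(x_j)>r_j'w(x_j')$. This condition is invariant under dilations, and it keeps $X_j$ away from $o$ once $r_j'=1$, so the vertex plays no role. We conclude that $\lambda_0=0$, and hence that $w$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delaunay}]
By Theorem~\ref{thm:main}, $u(t,x)=v(t)$. By \eqref{helmholtz}, the integral of $\cR_\sigma$ over $y\in M$ depends only on $n$, $\sigma$, and $t-t'$, and not on $M$. Therefore $v$ also solves \eqref{Qdual} on $\R\times\mathbb S^{n-1}$. By Proposition~\ref{prop:green}~(ii), the function $|y|^{-\gamma}v(-\ln|y|)$ is a radial solution to the equation in Theorem~\ref{thm:flat}. This gives the three alternatives, the radial bubbles corresponding to multiples of $\cosh(t-T)^{-\gamma}$. The metric is complete when $v$ is bounded away from zero, and it has finite diameter in the remaining case. The last assertion follows from Lemma~\ref{lm:integer}.
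\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sobolev}]
Normalize the measure on $M$ to have mass one, and let $1<q<p$. The operator $P_{2\sigma}$ is positive and elliptic of order $2\sigma$, so $P_{2\sigma}^{-1}:L^{(q+1)/q}(M)\to L^{q+1}(M)$ is compact. Hence $\int_M\phi P_{2\sigma}^{-1}\phi$ attains its maximum $S_q$ on the unit sphere of $L^{(q+1)/q}(M)$. Since $\cR_\sigma>0$, there is a nonnegative maximizer $\phi$, and $u=\phi^{1/q}$ solves $S_qu=P_{2\sigma}^{-1}u^q$. This function is positive, and it is smooth by the usual subcritical bootstrap. By Theorem~\ref{thm:main}, it is constant, so $S_q=\Gamma(\gamma)/\Gamma(\gamma')$. By duality, $\|u\|_{L^{q+1}}^2\leqslant S_q\int_MuP_{2\sigma}u$ for all $u\in H^\sigma(M)$. We let $q\to p$ and undo the normalization.
\end{proof}

\appendix

\section{Identities for Bessel functions}\label{app:bessel}
We recall from \cite{Watson} that, for $\mu\geqslant0$ and $z>0$,
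\begin{equation}\label{series}
I_\mu(z)=\sum_{l\geqslant0}\frac{(z/2)^{\mu+2l}}{l!\,\Gamma(\mu+l+1)}=\frac{(z/2)^\mu}{\sqrt\pi\,\Gamma(\mu+\frac12)}\int_{-1}^1e^{zt}(1-t^2)^{\mu-\frac12}\ud t.
\end{equation}
In terms of $\kappa_j$, Bessel's equation reads
\begin{equation}\label{ode}
\kappa_j''+\frac dz\kappa_j'-\frac{\mu_j^2-\nu^2}{z^2}\kappa_j=\kappa_j.
\end{equation}
Both $I_\mu(z)$ and $I_\mu'(z)$ are asymptotic to $(2\pi z)^{-1/2}e^z$ as $z\to+\infty$. Hence, for fixed $j$,
\begin{equation}\label{asymp}
\kappa_j(z)\sim\kappa_j'(z)\sim(2\pi)^{-\frac12}z^{-\frac d2}e^z\quad\text{as}\quad z\to+\infty.
\end{equation}

\begin{lemma}
For $0<\sigma<\mu+\frac12$, one has
\begin{equation}\label{mellin}
c_{0,\sigma}\int_0^\infty z^{-\sigma-\frac12}e^{-z}I_\mu(z)\ud z=\frac{\Gamma(\mu+\frac12-\sigma)}{\Gamma(\mu+\frac12+\sigma)}.
\end{equation}
\end{lemma}

\begin{proof}
Insert the integral in \eqref{series} and integrate first in $z$. The integral in \eqref{mellin} becomes
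\[
\frac{2^{-\mu}\Gamma(\mu+\frac12-\sigma)}{\sqrt\pi\,\Gamma(\mu+\frac12)}\int_{-1}^1(1-t)^{\sigma-1}(1+t)^{\mu-\frac12}\ud t=\frac{2^\sigma\Gamma(\sigma)}{\sqrt{2\pi}}\,\frac{\Gamma(\mu+\frac12-\sigma)}{\Gamma(\mu+\frac12+\sigma)}.\qedhere
\]
\end{proof}

\section{The differential equation at integer orders}\label{app:integer}
If $\Ric_g=(d-1)g$, then $\cC$ is Ricci-flat and its GJMS operators are the powers of $-\Delta$ \cite{Gover}. The next lemma shows that the dual formulation on the cylinder loses no solutions.

\begin{lemma}\label{lm:integer}
Assume \eqref{H}, let $k=1$, and let $\sigma<\frac n2$ be a positive integer. If $u>0$ is smooth on $\R\times M$ and $\tilde u=r^{-\gamma}u(-\ln r,x)$ solves $(-\Delta)^\sigma\tilde u=\tilde u^p$ on $\cC$, then $u$ solves \eqref{Qdual} with $f(s)=s^p$.
\end{lemma}

\begin{proof}
In the variable $t=-\ln r$, the equation is $\mathscr Pu=u^p$, where
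\[
\mathscr P=\prod_{l=0}^{\sigma-1}\big(-\partial_t^2+(B+\sigma-1-2l)^2\big)
\]
is a formally self-adjoint differential operator. Notice that $B+\sigma-1-2l\geqslant\gamma>0$. We test the equation with $\chi(t-T)^L$, where $\chi$ is a fixed cut-off function and $L$ is a large integer. H\"older's inequality gives
\[
\int u^p\chi^L\leqslant C\int u\chi^{L-2\sigma}\leqslant C\Big(\int u^p\chi^L\Big)^{1/p},
\]
with $C$ independent of $T$. So $u$ and $u^p$ are uniformly locally integrable. By \eqref{helmholtz} and \eqref{asymp}, $\int_M\cR_\sigma\ud x$ is an integrable function of $t-t'$. Hence $u_1=\int\cR_\sigma u^p$ is also uniformly locally integrable.

The function $u_1$ is continuous. Indeed, Lemma~\ref{lm:link} with $\beta=0$ and $\alpha\geqslant0$ gives $\partial_rG_\alpha\leqslant G_\alpha$, whence $K_z\leqslant K_0e^z$. So $\cR_\sigma$ is continuous for $t\neq t'$ and bounded by $C(\cosh(t-t')-1)^{-\gamma}$, which takes care of the distant part of $u^p$. For the remaining smooth compactly supported part, we use Proposition~\ref{prop:green}~(ii) and dominated convergence, since its heat flow is $\mathcal O(\min\{1,\tau^{-n/2}\})$ by \eqref{heat}.

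By Proposition~\ref{prop:green}~(ii) and the spectral theorem, $\int\cR_\sigma\mathscr P\phi=\phi$ for all test functions $\phi$. Thus $\mathscr P(u-u_1)=0$ in the sense of distributions. Each coefficient $\int_M(u-u_1)\varphi_j\ud x$ is then a uniformly locally integrable solution to an ordinary differential equation with constant coefficients, whose characteristic roots are real and nonzero. Such a solution vanishes, and therefore $u=u_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADKRWY} J.~H. Andrade, A.~DelaTorre, T.~K\"onig, J.~Ratzkin, J.~Wei, and H.~Yang, \emph{Classification of Delaunay-type singular solutions to higher-order fractional Yamabe equations}, arXiv:2612.27151.

\bibitem{AWY} J.~H. Andrade, J.~Wei, and Z.~Ye, \emph{Complete metrics with constant fractional higher order $Q$-curvature on the punctured sphere}, arXiv:2307.03700.

\bibitem{AC} B.~Andrews and J.~Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE \textbf{6} (2013).

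\bibitem{Beckner} W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993).

\bibitem{BVV} M.-F. Bidaut-V\'eron and L.~V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. \textbf{106} (1991).

\bibitem{CGS} L.~Caffarelli, B.~Gidas, and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem{Case} J.~S. Case, \emph{The Obata--V\'etois argument and its applications}, arXiv:2309.12431.

\bibitem{CaseGover} J.~S. Case and A.~R. Gover, \emph{The GJMS operators in geometry, analysis, and physics}, survey article (2025).

\bibitem{CaseMalchiodi} J.~S. Case and A.~Malchiodi, \emph{A factorization of the GJMS operators of special Einstein products and applications}, arXiv:2310.12013.

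\bibitem{ChangGonzalez} S.-Y.~A. Chang and M.~d.~M. Gonz\'alez, \emph{Fractional Laplacian in conformal geometry}, Adv. Math. \textbf{226} (2011).

\bibitem{Cheeger} J.~Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. \textbf{18} (1983).

\bibitem{CLO} W.~Chen, C.~Li, and B.~Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. \textbf{59} (2006).

\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975).

\bibitem{ChengYau} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975).

\bibitem{Escobar} J.~F. Escobar, \emph{Uniqueness theorems on conformal deformation of metrics, Sobolev inequalities, and an eigenvalue estimate}, Comm. Pure Appl. Math. \textbf{43} (1990).

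\bibitem{FG} C.~Fefferman and C.~R. Graham, \emph{The ambient metric}, Ann. of Math. Stud. 178, Princeton University Press, 2012.

\bibitem{FrankKonig} R.~L. Frank and T.~K\"onig, \emph{Classification of positive singular solutions to a nonlinear biharmonic equation with critical exponent}, Anal. PDE \textbf{12} (2019).

\bibitem{GidasSpruck} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem{Gover} A.~R. Gover, \emph{Laplacian operators and $Q$-curvature on conformally Einstein manifolds}, Math. Ann. \textbf{336} (2006).

\bibitem{GJMS} C.~R. Graham, R.~Jenne, L.~J. Mason, and G.~A.~J. Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. \textbf{46} (1992).

\bibitem{GZ} C.~R. Graham and M.~Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. \textbf{152} (2003).

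\bibitem{HSU} H.~Hess, R.~Schrader, and D.~A. Uhlenbrock, \emph{Domination of semigroups and generalization of Kato's inequality}, Duke Math. J. \textbf{44} (1977).

\bibitem{Ilias} S.~Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier \textbf{33} (1983).

\bibitem{Konig} T.~K\"onig, \emph{Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation}, arXiv:2612.02331.

\bibitem{Li} Y.~Y. Li, \emph{Remark on some conformally invariant integral equations: the method of moving spheres}, J. Eur. Math. Soc. \textbf{6} (2004).

\bibitem{LiZhu} Y.~Y. Li and M.~Zhu, \emph{Uniqueness theorems through the method of moving spheres}, Duke Math. J. \textbf{80} (1995).

\bibitem{LinWu} D.~Lin and W.~Wu, \emph{Rigidity of conformal metrics with constant sixth-order $Q$-curvature}, arXiv:2610.06573.

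\bibitem{Obata62} M.~Obata, \emph{Certain conditions for a Riemannian manifold to be isometric with a sphere}, J. Math. Soc. Japan \textbf{14} (1962).

\bibitem{Obata71} M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971/72).

\bibitem{Vetois} J.~V\'etois, \emph{Uniqueness of conformal metrics with constant $Q$-curvature on closed Einstein manifolds}, Potential Anal. \textbf{61} (2024).

\bibitem{Watson} G.~N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
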